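# Logarithmic poles in almost complex structures.

Claude

*Autonomous unpublished manuscript*

**Abstract:** On an almost complex manifold of any dimension, the set where a $J$-plurisubharmonic function has Lelong number at least $c>0$ is a union of $J$-holomorphic subvarieties, each closed in the complement of those of higher dimension. In real dimension 4, on compact tamed manifolds and on the six-sphere, their closures are subvarieties, so that Siu's theorem holds in its usual form.

A.M.S. Classification: 32Q60, 32U05, 32U25, 49Q15

**INTRODUCTION.** Every point of an almost complex manifold is locally a logarithmic pole of a $J$-plurisubharmonic function (Chirka, see [I-R]). $J$-holomorphic curves and submanifolds are poles of log log type ([Ro1], [E1]). Rosay [Ro2] showed that a $J$-holomorphic curve may or may not be a logarithmic pole. Here we take up the converse question: on which sets can logarithmic poles occur at all?

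For integrable $J$ the answer is Siu's theorem [Si]: upper level sets of Lelong numbers are analytic. The classical proofs construct holomorphic functions, and a general $J$ has no nonconstant ones. Elkhadhra ([E2], Problem P2) asked for an almost complex version for closed positive currents; see [TWZZ] for such currents in dimension 4. For functions there is a further difficulty, since $i\partial\bar\partial u$ is positive ([Pa], [H-L]) but in general not closed. For currents that are not closed Siu's theorem can fail even on domains in $\mathbf C^n$; see [DNN], which treats compact Kähler manifolds.

We show that *the logarithmic poles of an arbitrary $J$-plurisubharmonic function form $J$-holomorphic subvarieties*. Throughout, $(M,J)$ is a $\mathcal C^\infty$ almost complex manifold of real dimension $2n$, with a Hermitian metric whose $(1,1)$-form is $\omega$.

**Definition.** *An upper semicontinuous function, not identically $-\infty$ on any component, is $J$-plurisubharmonic if it is subharmonic or identically $-\infty$ on each $J$-holomorphic disc. A function $u$ is quasi-plurisubharmonic if it is locally the sum of such a function and a smooth one. We set*
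$$\nu(x)=\lim_{r\to0}\frac{\sup_{B(x,r)}u}{\log r},\qquad E_c=\{\nu\ge c\}.$$

The limit exists by Lemma 3.

**Definition.** *A $J$-subvariety of dimension $p$ is the support, possibly empty, of a closed locally integer rectifiable current of dimension $2p$ whose tangent planes are almost everywhere $J$-complex and positively oriented. For $p=0$ it is a closed discrete set.*

Such currents are semicalibrated by $\omega^p/p!$. By the monotonicity formula, their mass in a small ball of radius $r$ centered on the support is at least $r^{2p}/C$, where $C$ depends only on the metric and $J$. A $J$-subvariety is a smooth $J$-complex submanifold outside a closed set of Hausdorff dimension at most $2p-2$ [Sp]. That set is discrete if $p=1$ [DSS].

**Theorem 1.** *Let $u$ be quasi-plurisubharmonic and $c>0$. Then $E_c=Z_{n-1}\cup\dots\cup Z_0$, where $Z_p$ is a $J$-subvariety of dimension $p$ of the open set $M\setminus\bigcup_{k>p}Z_k$.*

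In particular a nonempty $E_c$ has even Hausdorff dimension, and locally finite measure in that dimension. It is discrete unless it contains a nonconstant $J$-holomorphic disc.

**Theorem 2.** *The closure of every $Z_p$ is a $J$-subvariety of $M$ in each of the following cases:*

*(a) $n=2$;*

*(b) $M$ is compact and $J$ is tamed by a symplectic form;*

*(c) $M$ is compact and $E_c$ contains no $J$-complex submanifold of complex dimension $\ge2$.*

By [Gr], case (c) covers every $u$ on $S^6$ with its octonionic structure. Outside these cases one part of Siu's theorem is not proved here, namely that $Z_p$ has finite volume near the higher layers. For example, when $n\ge3$ we do not exclude locally that isolated points of $E_c$ accumulate on a curve in $E_c$.

Part 0 explains the idea, and Part I collects some inequalities. In Part II we smooth $u$. Part III produces a current carried by the poles, and Part IV bounds its density from below. In Part V we divide it by its density and get a closed current. The theorems are proved in Parts VI and VII. Three lemmas are left to an Appendix.

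## 0. Residues.

If $v=\log|(z_1,\dots,z_q)|$ on $\mathbf C^n$, the forms $\epsilon e^{\epsilon v}dv\wedge d^cv\wedge(dd^cv)^{q-1}$ tend, as $\epsilon\to0$, to a multiple of the current of integration on the poles. We shall use these forms, with $v$ obtained from $u$ by the attenuation of Kiselman [Ki] and Demailly [De]. Two things change.

First, smoothing need not preserve $J$-plurisubharmonicity. What remains is positivity of $d(d^cv+\beta)$ for some *bounded* 1-form $\beta$. On a curve this is the familiar similarity principle; compare [H-C].

Second, $dd^cv$ has a part of type $(2,0)$, which also appears in Pliś's work in dimension 4 [Pl]. Rescaling need not make it small. For instance, the structure whose discs satisfy $\bar\partial z_1=\bar\partial z_2=0$, $\bar\partial z_3=\bar z_1\overline{\partial z_2}$ is invariant under $z\mapsto(tz_1,tz_2,t^2z_3)$, $t>0$. So we cannot show that the limit current $S$ is closed. We only get $dS=\eta\wedge S$ and a lower bound for $dd^cS$.

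This is how $\theta[Z]$ behaves when $\log\theta$ is plurisubharmonic, and we prove that $S$ divided by its density is closed. For integrable structures a related theorem is due to Dinh and Lawrence [D-L]. Our argument is a renormalization in the spirit of [DiP-L].

## I. Preliminary Inequalities.

Constants $C$ are uniform on compact sets. Currents are regarded as forms with distribution coefficients. The *diagonal part* of a form of degree $2k$ is its part of type $(k,k)$, and the rest is *off-diagonal*. For real 2-forms, $\Omega\ge\Omega'$ means that $\Omega(X,JX)\ge\Omega'(X,JX)$ for all $X$.

For a 1-form $\alpha$ put $\alpha^c=-\alpha\circ J$, and let $d^cf=(df)^c=i(\bar\partial f-\partial f)$. The off-diagonal part of $dd^cf$ is linear in $df$, with smooth coefficients. For real 1-forms $\alpha,\beta$,
$$\alpha\wedge(\alpha^c+\beta)\ge\tfrac12\alpha\wedge\alpha^c-|\beta|^2\omega,\tag{E1}$$
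$$\alpha^c\wedge\beta\ \text{ and }\ -\alpha\wedge\beta^c\ \text{ have the same diagonal part.}\tag{E2}$$

For $\lambda$ of type $(k,0)$ let $\langle\lambda\rangle=i^{k^2}\lambda\wedge\bar\lambda$. We call sums of such forms *positive*. Products of positive forms are positive.

**Lemma 1.** *Let $\Omega\ge0$ be a 2-form on $\mathbf C^n$ with diagonal part $H$.*

*(i) The forms $(\Omega^j)^{j,j}$ and $(\Omega^j)^{j,j}-H\wedge(\Omega^{j-1})^{j-1,j-1}$ are positive.*

*(ii) If $k+l=2j$ and $\lambda,\lambda'$ have types $(n-k,0)$, $(n-l,0)$, then*
$$|\Omega^j\wedge\lambda\wedge\bar\lambda'|^2\le C\,(\Omega^k\wedge\langle\lambda\rangle)(\Omega^l\wedge\langle\lambda'\rangle).$$

**Proof.** Write $\Omega=\alpha+H+\bar\alpha$ and $H^m=\sum_I\langle h_I\rangle$. The diagonal terms of $\Omega^j$ are $\frac{j!}{s!s!m!}\langle\alpha^s\wedge h_I\rangle$ with $2s+m=j$. Those of $H\wedge\Omega^{j-1}$ are $m/j$ times these, which gives (i). The form in (ii) is a combination of terms of modulus $|\alpha^s\wedge h_I\wedge\lambda|\,|\alpha^{s'}\wedge h_I\wedge\lambda'|$, with $2s+m=k$ and $2s'+m=l$. The squares of the two factors occur on the right hand side. ∎

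Let $U$ be a small coordinate ball, and let $\omega_0=d\varpi\ge\omega$ on $U$. Choose unitary maps $A_x:T_xM\to\mathbf C^n$ depending smoothly on $x$. On $U\times U$ set
$$\xi=A_x(y-x),\qquad s=(|\xi|^2+r^2)^{1/2},\qquad\varphi=\log s\qquad(0\le r\le\operatorname{diam}U).$$
Let $\Gamma^0$ be the pull-back by $\xi$ of the standard form $d^c\log s$ on $\mathbf C^n$. Put
$$\Gamma=\Gamma^0+C_0(\varpi_x+\varpi_y),\qquad\Theta^0=d\Gamma^0,\qquad\Theta=d\Gamma .$$
Subscripts $x,y$ indicate the factor on which a form lives. We assume $s\le1$.

**Lemma 2.** *If $C_0$ and then $C'$ are large and $U$ is small, the following hold.*

*(i) $|\Gamma-d^c\varphi|\le C$, $|d\varphi|\le C/s$ and $|\Theta|\le C/s^2$. The off-diagonal part of $\Theta^k$ is $O(s^{1-2k})$.*

*(ii) $\Theta\ge\omega_x+\omega_y$. Both $\Theta$ and $\Theta^0$ have norm at most $C$ for the Hermitian metric $\Theta(Z,JZ)$.*

*(iii) For fixed $x$, $\Theta\ge\omega/(Cr^2)$ on $B(x,3r)$, and Chirka's function $g_{x,r}=\log s+C's$ satisfies $dd^cg_{x,r}\ge\Theta$.*

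**Proof.** We have $d\xi(JZ)=i\,d\xi(Z)+Y'$ with $|Y'|\le C|\xi||Z|$. This gives (i). Let $h\le C/s^2$ be the standard Levi form of $\log s$, viewed as a real symmetric form, and let $Y=d\xi(Z)$. Then
$$\Theta^0(Z,JZ)=h(iY,iY+Y')\ge\tfrac12h(Y,Y)-C|Z|^2,\qquad|\Theta^0(Z_1,Z_2)|^2\le h(Y_1,Y_1)h(Y_2,Y_2).$$
This gives (ii) and the first part of (iii). Finally, for fixed $x$, $dd^c\log s=\Theta+O(1/s)$ and $dd^cs\ge\omega/(Cs)$. ∎

Shrinking $U$, we also assume $C's\le1$. Let $\omega_\xi$ be the pull-back by $\xi$ of the standard Kähler form. When $r=0$,
$$\omega_\xi=\tfrac12|\xi|^2(\Theta^0+2\,d\varphi\wedge\Gamma^0).\tag{E3}$$

## II. Smoothing.

Fix $u$ and $c$. We work on a relatively compact open set, which is all of $M$ if $M$ is compact. Let $H\ge-C\omega$ be the diagonal part of $dd^cu$. By Lemma A2,
$$\int_{B_r}|H|\le Cr^{2n-2},\qquad\int_{B_r}|du|\le Cr^{2n-1}.\tag{E4}$$

As in [De] and [Pa], we use the exponential map of the Chern connection. Its torsion vanishes on pairs $(X,JX)$. So along the geodesic $k(t)=\exp_x(tX)$ the field $tJk'(t)$ solves the Jacobi equation up to $O(|X|^3)$. Therefore
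$$(D\exp_x)_X(JX)=J(D\exp_x)_X(X)+O(|X|^3).\tag{E5}$$
Let $\varrho$ be a smooth radial probability density supported in the unit ball. For $t\le t_0\ll0$ set
$$\Phi(x,t)=\int_{T_xM}u(\exp_xe^tX)\,\varrho(X)\,dX+C_1e^{2t}-C_2 .$$
We regard $\Phi$ as a function of $x$ and $\tau=t+i\vartheta$.

**Lemma 3.** *For large $C_1$ there is a uniformly bounded smooth 1-form $\beta$ in the variable $x$, depending smoothly on $t$, such that*
$$d(d^c\Phi+\beta)\ge e^{2t}dt\wedge d\vartheta-C\omega .$$
*The function $\Phi$ is strictly convex in $t$, and $\Phi_t$ decreases to $\nu$ as $t\to-\infty$. Moreover $|d_x\Phi|\le Ce^{-t}$ and*
$$0\le\Phi_t\le Ce^{2t}+Ce^{(1-2n)t}\int_{B(x,e^t)}|du|\le C.$$

**Proof.** Locally let $y_a(x,\tau)=\exp_x(A_x^{-1}e^\tau a)$ and $r=e^t$. Write Av for the average against $\varrho(a)da$. For a tangent vector $Z=(X,\sigma)$ put $dy_a(Z)=Y$ and $dy_a(JZ)=JY+Y'$. By (E5),
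$$|Y|\le C(|X|+r|\sigma|),\qquad|Y'|\le C(r|X|+r^3|\sigma|).$$
The Cauchy–Schwarz inequality for $H+C\omega$ gives
$$dd^cu(Y,JY+Y')\ge-C\big(|Y|^2+(1+|H|)|Y'|^2+|du||Y||Y'|\big).$$
By (E4) the averages of $|H|$ and $|du|$ are $O(r^{-2})$ and $O(r^{-1})$. Hence
$$d\operatorname{Av}(y_a^*d^cu)\ge-C(\omega+r^2dt\wedge d\vartheta).$$

The form $\operatorname{Av}(y_a^*d^cu)-d^c\operatorname{Av}(u\circ y_a)$ is $Z\mapsto\operatorname{Av}(du(Y'))$. Write it as $\beta+\beta_1dt+\beta_2d\vartheta$; it does not depend on $\vartheta$. Take $y$ as the variable of integration, so that derivatives fall on a kernel which is smooth at scale $r$. Then (E4) gives
$$|\beta|\le C,\qquad|d_x\beta_i|\le Cr,\qquad|\partial_t\beta_i|\le Cr^2.$$
So dropping $\beta_1dt+\beta_2d\vartheta$ costs another $C(\omega+r^2dt\wedge d\vartheta)$. The term $C_1e^{2t}$ pays for the part in $dt\wedge d\vartheta$. Patching the local forms $\beta$ by a partition of unity in $x$ costs $C\omega$.

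The inequality implies convexity, and the derivative bounds follow from (E4). By Lemma A2, $\Phi=\sup_{B(x,e^t)}u+O(1)$, which identifies the limit of $\Phi_t$. ∎

Choose $C_2$ so that $\Phi\le c(t_0-1)-2$. For $0<b\le c$ put
$$D_b(\delta)=\{x:\ \Phi(x,\log\delta)\le b\log\delta\}.$$
By convexity these closed sets decrease to $E_b$ as $\delta\to0$.

**Definition.** *$u$ is $p$-thin at level $b$ near $x$ if there are a neighborhood $V$ of $x$ and $K,\kappa>0$ such that, for all small $\rho$, the set $V\cap D_b(\rho^K)$ is covered by at most $\rho^{\kappa-2p-2}$ balls of radius $\rho$.*

This property passes to higher levels. It implies $\mathcal H^{2p+2}(E_b\cap V)=0$, and for $p=-1$ it implies $E_b\cap V=\emptyset$.

*Every $u$ is $(n-1)$-thin at every level.* Indeed $\Phi\ge Ct$. So for large $K$, convexity gives $\Phi_t(x,\log\rho)\ge b/2$ on $D_b(\rho^K)$. At such points $\int_{B(x,\rho)}|du|\ge\rho^{2n-1}/C$, so $C\rho^{1-2n}$ balls suffice.

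Now fix $b$. For a large parameter $L$ put
$$\Psi=\Phi-bt+e^{-t-L}+\frac1{t_0-t},\qquad v(x)=\min_{t<t_0}\Psi(x,t).$$
The minimum is attained at a single point $t(x)$, which depends smoothly on $x$. Taking $t=t_0-1$ shows $v\le0$. On $U$ set
$$\gamma=d^cv+\beta|_{t=t(x)}+C_3\varpi,\qquad\Omega=d\gamma .$$
On the hypersurface $\{\Psi_t=0\}$, the form $d^c\Psi+\beta+C_3\varpi$ is the pull-back of $\gamma$. Every vector $X$ lifts to a vector $Z$ such that $Z$ and $JZ$ are tangent to this hypersurface. So for large $C_3$, Lemma 3 gives
$$|\gamma-d^cv|\le C,\qquad\Omega\ge\omega .$$
From now on no constant depends on $L$. The bounds $\Phi\ge Ct$ and $|d_x\Phi|\le Ce^{-t}$ give, for large $T$ and for small $\delta\ge e^{-L}$,
$$\{v<-T\}\subset D_b(e^{-T/C}),\qquad v\le(b'-b)\log\delta+C\ \text{ on }B(y,\delta)\text{ if }y\in D_{b'}(\delta).\tag{E6}$$

## III. The Residual Current.

Put
$$\mu_j=\Omega^j\wedge\omega^{n-j},\qquad e_j=dv\wedge d^cv\wedge\Omega^{j-1}\wedge\omega^{n-j},\qquad e_0=0.$$
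Indices run from $0$ to $n$. By Lemma 1 these densities are nonnegative and increase with $j$, and
$$|(\Omega^j)^{k,l}|\le C\sqrt{\mu_k\mu_l},\quad|(\partial v\wedge\Omega^j)^{k,l}|\le C\sqrt{e_k\mu_l},\quad|(dv\wedge d^cv\wedge\Omega^j)^{k,l}|\le C\sqrt{e_ke_l}.\tag{E7}$$

Let $w=e^{\epsilon v}$, $m_0=\mu_0$, and $m_j=w(\mu_j+\epsilon e_j)$ for $j\ge1$. By (E7), replacing $d^cv$ by $\gamma$ changes $e_j$ by at most $C\sqrt{e_j\mu_j}$. So for small $\epsilon$,
$$\tfrac12m_j\le w(\Omega^j+\epsilon\,dv\wedge\gamma\wedge\Omega^{j-1})\wedge\omega^{n-j}\le2m_j.\tag{E8}$$
The middle term equals $d(w\gamma\wedge\Omega^{j-1})\wedge\omega^{n-j}$. Let $\chi$ be a cutoff equal to 1 on $B_\rho$ and supported in $B_{2\rho}$, with $|d\chi|\le C/\rho$. Stokes' formula and (E7) give
$$\int\chi^{2j}m_j\le\frac C\rho\sum_{k+l=2j-1}\int\chi^{k+l}\,w\sqrt{(\mu_k+e_k)\mu_l}.\tag{E9}$$
Here $w\sqrt{(\mu_k+e_k)\mu_l}\le\sqrt{m_km_l/\epsilon}$. So Lemma A1 applies to $x_j=(\epsilon\rho^2)^j\int_{B_{2\rho}}\chi^{2j}m_j$, and gives $x_j\le C\rho^{2n}$. Taking $\epsilon=1/T$, we get
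$$\int_{B_\rho\cap\{v\ge-T\}}(\mu_j+e_j)\le CT^{n+1}\rho^{2n-2j}.\tag{E10}$$

**Proposition 1.** *Let $u$ be $p$-thin at level $b$ near $x_0$, with $0\le p<n$, and let $q=n-p$. On a small ball $V$ about $x_0$, the construction below gives currents $S,W,Q$ of finite mass, supported in $E_b$, with these properties.*

*(i) $S$ is real of type $(q,q)$, and $W$ has type $(q,q+1)$. We have $dS=-W-\bar W$ and $Q=d(i\bar W-iW)$.*

*(ii) For test forms $\lambda,\lambda'$ of types $(p,0)$, $(p-1,0)$,*
$$\Big|\int W\wedge\lambda\wedge\bar\lambda'\Big|^2\le C\int S\wedge\langle\lambda\rangle\int Q\wedge\langle\lambda'\rangle ,$$
*and both integrals on the right are nonnegative.*

*(iii) The measure $\sigma=S\wedge\omega^p$ satisfies $\sigma(B(x,r))\le Cr^{2p}$. If a cutoff $\chi$ equals 1 near a compact set, then $\int_y\chi S\wedge\Theta^p\le C$, uniformly in $r>0$ and in $x$ in that set.*

**Proof.** (1) *Mass bounds.* By (E6), thinness and (E10), there is $\kappa'>0$ such that
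$$\int_{V\cap\{-T-1\le v<-T\}}(\mu_j+e_j)\le Ce^{-\kappa'T}\qquad(j<q).\tag{E11}$$
For the other $j$ these integrals grow at most polynomially. Summing over $T$, we get
$$\int_V\sqrt{(\mu_k+e_k)(\mu_l+e_l)}\le C\qquad\text{if }\min(k,l)<q.\tag{E12}$$
For $j=q$ every term in (E9) is of this kind, so $\int\chi^{2q}m_q\le C$. For $j>q$, apply Lemma A1 starting at the index $q$, with $\rho$ fixed. After shrinking $V$,
$$\int_Vm_j\le C\epsilon^{q-j}\quad(j\ge q),\qquad\int_V\mu_q\le C.\tag{E13}$$

(2) *Limits.* Put $\hat m_q=\epsilon we_q$, and $\hat m_j=\epsilon^{j-q}m_j$ for $j>q$. Below, "lim" means that first $L\to\infty$ and then $\epsilon\to0$. Both limits are taken along sequences for which all the families of bounded mass that we use converge weakly.

Let $\sigma_j=\lim\hat m_j$. By (E10) the mass of $\hat m_j$ on $\{v\ge-T\}$ is at most $C(T)\epsilon$. So $\sigma_j$ is supported in $E_b$.

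Call a family *negligible* if its mass tends to 0 in this iterated limit. By (E12) and (E13), $\epsilon\mu_q$ is negligible, and so is $\epsilon$ times the integrand of (E12).

The families $\sqrt{\hat m_k\,w\mu_q}$ are also negligible. To see this, arrange that the images of $\mu_q|_V$ under $v$ converge vaguely, as $L\to\infty$, to a finite measure on $(-\infty,0]$. Since $e^{\epsilon t}$ vanishes at $-\infty$,
$$\limsup_{L\to\infty}\int_{V\cap\{v<-T\}}w\mu_q\longrightarrow0\quad\text{as }T\to\infty,\text{ uniformly in }\epsilon.\tag{E14}$$
Now split $V$ at $v=-T$ and use the Cauchy–Schwarz inequality.

Multiply (E9) by $\epsilon^{j-q}$, for $j>q$. Up to negligible terms, the integrands are bounded by $\chi^{k+l}\sqrt{\hat m_k\hat m_l}$ with $k,l\ge q$. Lemma A1 gives
$$\rho^{2(j-q)}\sigma_j(B_\rho)\le C\sigma_q(B_{2\rho}).\tag{E15}$$
This constant depends only on the one in (E9).

(3) *The currents.* Define
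$$S=\lim\epsilon w\,dv\wedge\gamma\wedge\Omega^{q-1},\qquad W=\lim\epsilon w\,(\partial v\wedge\Omega^q)^{q,q+1}.$$
By (E7) and (2), we may replace $\gamma$ by $d^cv$ in $S$ and discard the off-diagonal part. So $S$ has type $(q,q)$, and $\sigma=\sigma_q$.

All other components of $\epsilon w\,\partial v\wedge\Omega^q$ are negligible, and so is $\epsilon w\Omega^q$. Therefore
$$dS=-\lim\epsilon w\,dv\wedge\Omega^q=-W-\bar W,\qquad\lim\epsilon w\,\gamma\wedge\Omega^q=i\bar W-iW.$$
Differentiating the last identity gives
$$Q=\lim\epsilon w\,(\Omega^{q+1}+\epsilon\,dv\wedge d^cv\wedge\Omega^q).$$
Lemma 1, applied to $\partial v\wedge\lambda$ and $\lambda'$, now gives (ii). By (E7) and (E15), $W$ and $Q$ have finite mass, and
$$|W|(B_\rho)\le C\rho^{-1}\sigma(B_{2\rho}),\qquad|Q|(B_\rho)\le C\rho^{-2}\sigma(B_{2\rho}).$$

(4) *Density.* We may assume $p\ge1$. The currents $d^c\varphi\wedge dS$ and $-d\varphi\wedge(i\bar W-iW)$ have the same diagonal part. Two integrations by parts and Lemma 2(i) give
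$$\int\chi S\wedge\Theta^p=\int\chi\varphi\,Q\wedge\Theta^{p-1}+O\Big(1+\int\chi s^{2-2p}|W|\Big).$$
Since $\varphi\le0$, the diagonal part of $\Theta^{p-1}$ makes a nonpositive contribution. The off-diagonal part contributes at most $C\int\chi|\log s|\,s^{3-2p}|Q|$.

Suppose that $\sigma(B_\rho)\le C\rho^a$ locally; this is true for $a=0$. Summing over dyadic shells and using Lemma 2(iii),
$$r^{-2p}\sigma(B(x,r))\le C\int\chi S\wedge\Theta^p\le C(1+r^{a+\frac12-2p}).$$
So $a$ can be replaced by $\min(a+\frac12,2p)$. After finitely many steps $a=2p$, and (iii) follows. ∎

## IV. Counting Poles.

**Proposition 2.** *In the setting of Proposition 1, let $b<b'\le c$. There is $\theta_0>0$ with the following property. If $B(x,8R)\Subset V$ and $\sigma(B(x,8R))<\theta_0R^{2p}$, then $u$ is $(p-1)$-thin at level $b'$ near $x$. Consequently*
$$\mathcal H^{2p}|_{E_{b'}}\le C\sigma\quad\text{on }V.$$
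*The constants $\theta_0$ and $C$ do not depend on $V$ or on the constants of thinness.*

**Proof.** By (E11), (E14) and (E15), we can fix a small $\epsilon$ such that, for all large $L$ in our sequence,
$$\sum_{j=0}^n(\epsilon R^2)^{j-n}\int_{B(x,3R)\cap\{w<1/2\}}m_j\le C\theta_0\,\epsilon^{-p}.\tag{E16}$$
Put $a=(b'-b)/2$ and $\Lambda=(C_4a\epsilon)^{-1/2}$, where $C_4$ is a large geometric constant. For small $r$ let $\rho=r/\Lambda$ and $\delta=r^{1/(a\epsilon)}$, and take $L\ge|\log\delta|$.

Let $y\in B(x,R)$, and let $y_1,\dots,y_k$ be $\rho$-separated points of $D_{b'}(\delta)\cap B(y,2r)$. We shall bound $k$.

(1) *Gluing.* Suppose $|\gamma_i-d^cv_i|\le C$ for $i=1,2$, and let $h:\mathbf R\to[0,1]$ be smooth and increasing. Consider
$$h(v_1-v_2)\gamma_1+(1-h(v_1-v_2))\gamma_2 .$$
By (E1) its differential is at least $h\,d\gamma_1+(1-h)\,d\gamma_2-C(\sup h')\,\omega$.

(2) *An upper bound.* Set
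$$\psi=\frac2\epsilon(g_{y,r}-\log R),\qquad f=e^{\epsilon\psi},\qquad v_1=\frac1\epsilon\log(w+f),\qquad\gamma_1=\frac{w\gamma+f\,d^c\psi}{w+f}.$$
Then $|\gamma_1-d^cv_1|\le C$. By (1), with $h'\le\epsilon/4$, we have $d\gamma_1\ge\omega/2$.

Let $\alpha\in(\frac14,\frac12)$ be a regular value of $w+f$, and let $G=\{w+f<\alpha\}$. Then $G\Subset B(x,3R)\cap\{w<1/2\}$. Since $w+f=\alpha$ on $\partial G$, Stokes' formula gives
$$\int_G(d\gamma_1)^n=\alpha^{-n}\int_G\big(d(w\gamma)+\epsilon^{-1}dd^cf\big)^n.$$
Here $f=s^2e^{2C's}/R^2$, so $|dd^cf|\le C/R^2$. Also $d(w\gamma)\ge0$ by (E1), and $(d(w\gamma))^j\wedge\omega^{n-j}\le Cm_j$ by (E8). Lemma 1(ii) and (E16) give
$$\int_G(d\gamma_1)^n\le C\theta_0\epsilon^{-p}.$$

(3) *A lower bound.* Let $\chi_i$ be standard cutoffs, equal to 1 on $B(y_i,\rho/4)$ and supported in $B(y_i,\rho/2)$. Set
$$v_2=\frac1{2\epsilon}g_{y,r}+a\sum_i\chi_i\,(g_{y_i,\delta}-\log\rho)-C_\epsilon .$$
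The cutoffs lower $dd^cv_2$ by at most $Ca\rho^{-2}\omega=C\omega/(C_4\epsilon r^2)$. For large $C_4$ the first term absorbs this, by Lemma 2(iii). So $dd^cv_2\ge\omega$ everywhere, and $dd^cv_2\ge a\omega/(C\delta^2)$ on $B(y_i,\delta)$.

Fix $h$ with small derivative, equal to 0 near $-\infty$ and to 1 near $+\infty$. Glue $\gamma_1$ and $d^cv_2$ as in (1). This gives a form $\gamma_3$ with $d\gamma_3\ge0$. Choose $C_\epsilon$, independent of $r$, so large that $\gamma_3=\gamma_1$ near $\partial G$.

On $B(y_i,\delta)$, (E6) gives, with errors independent of $r$,
$$v_1\le\frac2\epsilon\log r+O(1),\qquad v_2\ge\frac3{2\epsilon}\log r-O(1).$$
So for small $r$ these balls lie in $G$, and $\gamma_3=d^cv_2$ on them. By Lemma 1(i) and Stokes' formula,
$$ka^n/C\le\int_G(d\gamma_3)^n=\int_G(d\gamma_1)^n\le C\theta_0a^p\Lambda^{2p}.$$

(4) *Conclusion.* If $\theta_0$ is a small multiple of $a^q$, then $k\le\frac12\Lambda^{2p}$. Put $K=1/(a\epsilon)$. We have shown that the part of $D_{b'}(r^K)\cap B(x,R)$ in any small ball of radius $r$ is covered by at most $\frac12\Lambda^{2p}$ balls of radius $r/\Lambda$. Iterating proves $(p-1)$-thinness, with any $\kappa<\log2/\log\Lambda$.

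On the open set where this thinness holds, $E_{b'}$ is $\mathcal H^{2p}$-null. At all other points the lower $2p$-density of $\sigma$ is at least $\theta_0/C$. The last assertion follows. ∎

## V. Division by the Density.

**Proposition 3.** *Let $u$ be $p$-thin at level $b_0$ near $x_0$, with $0\le p<n$, and let $b_0<b'\le c$. On a neighborhood of $x_0$ independent of $b'$, the set $E_{b'}$ is rectifiable, has locally finite $\mathcal H^{2p}$ measure, and has $J$-complex tangent planes. Integration over it defines a closed current $[E_{b'}]$ of dimension $2p$.*

**Proof.** For $p=0$ this follows from Proposition 2. Let $p\ge1$, fix $b\in(b_0,b')$, and form $S$ at level $b$.

(1) *Structure of $S$.* By Proposition 2, applied at level $b_0$, the set $E_b$ has locally finite $\mathcal H^{2p}$ measure. A locally normal current of dimension $2p$ whose support has this property is rectifiable with real multiplicities ([T-Y], Theorem 2.11). So $S$ is rectifiable, with a multiplicity $\theta$.

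A real simple vector of type $(p,p)$ spans a complex plane. So the tangent planes $\Pi_x$ of $S$ are complex, and they are positively oriented. By Propositions 1 and 2, $\theta\le C$, and $\theta\ge1/C$ at $\mathcal H^{2p}$-almost every point of $E_{b'}$.

The inequality of Proposition 1(ii) holds pointwise for Radon–Nikodym densities. Hence $dS$ has a density in $L^2(\sigma)$. At $\sigma$-almost every $x$, the dilates of $dS$ converge to a constant form times $\mathcal H^{2p}|_{\Pi_x}$. This limit is closed, so its product with $d\ell$ vanishes for each linear function $\ell$ that vanishes on $\Pi_x$. It follows that
$$dS=\eta\wedge S,\qquad Q=d(\eta^c\wedge S)$$
for a real 1-form $\eta\in L^2(\sigma)$. Taking $\lambda=\eta^{1,0}\wedge\lambda'$ in the pointwise inequality, we get
$$Q\wedge\Upsilon\ge C^{-1}\eta\wedge\eta^c\wedge S\wedge\Upsilon\quad\text{for positive }(p-1,p-1)\text{-forms }\Upsilon.\tag{E17}$$

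Fix a cutoff $\chi$. On $\Pi_x$ every $(2p-1)$-form is divisible by $\omega^{p-1}$. So
$$d(\chi^2\omega^{p-1}\wedge S)=\chi^2\eta'\wedge\omega^{p-1}\wedge S,\qquad\chi\eta'\in L^2(\sigma).$$
We write $|\alpha|_S$ for the norm of the restriction of $\alpha$ to $\Pi_x$.

(2) *The function $\nu$ is constant along $S$.* For fixed $t$ let $\alpha_t=d_x^c\Phi+\beta$ and $\Omega_t=d_x\alpha_t+C\omega\ge0$. Let $h=\Phi+C|t|$, with $C$ so large that $h\ge|t|$. Integrate $d(h\alpha_t)$ against $\chi^2\omega^{p-1}\wedge S$. With $N^2=\int\chi^2|d_x\Phi|_S^2\,d\sigma$, Stokes' formula and (E1) give
$$N^2/C+|t|\int\chi^2\Omega_t\wedge\omega^{p-1}\wedge S\le C|t|(N+1).$$
So this integral is at most $C|t|$.

Lemma 3, evaluated on the vectors $X+z\,\partial_t$ with $z$ real, gives
$$|2\,d_x\Phi_t(X)+\partial_t\beta(JX)|^2\le4\,\Phi_{tt}\,\Omega_t(X,JX).$$
The function $F(t)=\int_{\operatorname{supp}\chi}\Phi_{tt}\,d\sigma$ is integrable on $(-\infty,t_0)$. Integrating in $t$, and using that $\beta$ is bounded, we get
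$$\int\chi\,|d_x\Phi(\cdot,-T)|_S\,d\sigma\le C+C\int_{-T}^{t_0}\sqrt{|t|F(t)}\,dt=o(T).$$
The functions $-\Phi(\cdot,-T)/T$ converge boundedly to $\nu$. Hence $d(f(\nu)S)=f(\nu)\,\eta\wedge S$ for smooth $f$. By pointwise approximation this also holds for the indicator function of $[b',\infty)$. So the restriction $S'$ of $S$ to $E_{b'}$ satisfies
$$dS'=\eta\wedge S'.\tag{E18}$$

(3) *An energy estimate on $S\times S$.* Take $r=e^{-4T}$ in Part I. Let $\chi_1$ be a cutoff equal to 1 near the support of $\chi$, and put
$$\Xi=\chi(x)^2\chi_1(y)\,\Theta^p\wedge\omega_x^{p-1}\wedge S_x\wedge S_y,\qquad\|\alpha\|^2=\int\alpha\wedge\alpha^c\wedge\Xi .$$
For real 1-forms we have
$$\int|\alpha\wedge\alpha'\wedge\Xi|\le C\|\alpha\|\,\|\alpha'\|,\tag{E19}$$
and this remains true with $\Theta^0$ in place of $\Theta$ on the left. Indeed $\omega_x^{p-1}$ is a sum of decomposable positive forms, so it suffices to check the pointwise inequality on complex subspaces of dimension $p+1$. There it follows from Lemmas 1(i) and 2(ii).

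By Proposition 1(iii), $\|\zeta_x\|\le C\|\chi\zeta\|_{L^2(\sigma)}$ for every 1-form $\zeta$ on $V$. Moreover, in either variable,
$$\int s^{-2p}d\sigma\le CT,\qquad\int s^{1-2p}d\sigma\le C.\tag{E20}$$
In particular $\|\Gamma-d^c\varphi\|^2\le CT$. We claim that
$$\|d\varphi\|\le CT.\tag{E21}$$

Put $h=\varphi+4T\in[0,4T]$ and $G=\frac12h^2-9T^2\in[-9T^2,-T^2]$. In what follows, terms containing $d\chi_1$ live away from the diagonal and are $O(T^2)$. Integrate $d(h\Gamma)=d\varphi\wedge\Gamma+h\Theta$ against $\Xi$. Since $\Theta\wedge\Xi\ge0$,
$$\|d\varphi\|^2\le C\sqrt T\|d\varphi\|+\int h\Gamma\wedge\eta'_x\wedge\Xi+I+CT^2,\qquad I=\int h\Gamma\wedge\eta_y\wedge\Xi.$$
By (E19), the term with $\eta_x'$ is at most $CT(\|d\varphi\|+\sqrt T)$.

We have no direct bound for $\|\eta_y\|$, so we integrate by parts again in $I$. By (E2), Lemma 2(i) and (E20),
$$I=-\int dG\wedge\eta^c_y\wedge\Xi+O(T^2)=\int G\,\Xi_Q-\int G\,\eta_y^c\wedge\eta_x'\wedge\Xi+O(T^2),$$
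where $\Xi_Q$ is $\Xi$ with $S_y$ replaced by $Q_y$.

In $\int G\,\Xi_Q$, the off-diagonal part of $\Theta^p$ contributes $O(T^2)$, by (E20). The diagonal part, integrated against $-G\chi^2\omega_x^{p-1}\wedge S_x$, gives a positive form in $y$. So (E17) applies, and
$$I\le-C^{-1}T^2\|\eta_y\|^2+CT^2\|\eta_y\|+CT^2\le CT^2 .$$
This proves (E21).

(4) *The derivative of the density.* Let $K_\rho=\chi_0(|\xi|/\rho)\,\rho^{-2p}\omega_\xi^p$. Here $\chi_0\ge0$ is smooth, constant near 0 and supported in $[0,1]$. It is normalized so that $K_\rho$ has integral 1 on complex $p$-planes through $0$. Put
$$\theta_\rho(x)=\int_yK_\rho\wedge S_y.$$
These smooth functions converge to $\theta$ boundedly and $\sigma$-almost everywhere. Their differentials are the fiber integrals
$$d\theta_\rho=\int_yK_\rho\wedge\eta_y\wedge S_y+\int_ydK_\rho\wedge S_y .$$

The first term is dominated by the centered maximal function of $|\eta|$ with respect to $\sigma$, which lies in $L^2(\sigma)$. Let $x$ be a Lebesgue point of $\eta$ at which $S$ has a tangent plane, and let $X\in\Pi_x$. After dilation about $x$, the fiber becomes $\Pi_x$ with multiplicity $\theta(x)$. In the limit we may evaluate on the lift $(X,X)$ of $X$, which $d\xi$ annihilates. The result is $\theta(x)\eta(X)$. So the first term, restricted to $\Pi_x$, tends to $\theta\eta$ in $L^1_{loc}(\sigma)$.

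For the second term we average over $\log\rho\in[-2T,-T]$, and denote this average by a bar. By (E3),
$$\overline{dK}=k_T\,d\varphi\wedge(\Theta^0)^p\big|_{r=0},$$
where $|k_T|\le C/T$ and $k_T$ is supported in $N_T=\{e^{-2T}/C\le|\xi|\le e^{-T}\}$. Replacing $r=0$ by $r=e^{-4T}$ on $N_T$ changes the integrals below by $O(e^{-2T})$. Test against $\chi^2\zeta_x\wedge\omega_x^{p-1}\wedge S_x$ with $|\zeta|\le1$. By (E19) and (E21),
$$\int\chi^2\Big|\int_y\overline{dK}\wedge S_y\Big|_Sd\sigma\le C\Big(\int_{N_T}\chi^2\,\Theta^p|_{r=0}\wedge\omega_x^p\wedge S_x\wedge S_y\Big)^{1/2}+o(1).$$
By Proposition 1(iii) and Fatou's lemma, the last integrand is integrable off the diagonal. So the right hand side tends to 0.

Thus $|d\bar\theta-\theta\eta|_S\to0$ in $L^1_{loc}(\sigma)$ as $T\to\infty$. Let $f$ be smooth, with $f(t)=1/t$ near the essential range of $\theta$ on $E_{b'}$. By (E18),
$$d(S'/\theta)=\lim d(f(\bar\theta)S')=\big(f'(\theta)\theta+f(\theta)\big)\,\eta\wedge S'=0 .$$
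Since $S'/\theta=[E_{b'}]$, the Proposition is proved. ∎

## VI. Proof of Theorem 1.

Define $Z_p$, by descending induction, as the support of $\mathcal H^{2p}|_{E_c}$ in $M_p=M\setminus\bigcup_{k>p}Z_k$. We show at the same time that near each point of $M_p$ the function $u$ is $p$-thin at some level $b_0<c$. For $p=n-1$ this was seen in Part II.

Assume it for $p\ge0$. By Proposition 3, $Z_p$ is a $J$-subvariety of $M_p$. Let $x\in M_p\setminus Z_p$, and choose a small ball $B$ about $x$ with $\mathcal H^{2p}(E_c\cap B)=0$.

As $b$ increases to $c$, the sets $E_b\cap B$ decrease to $E_c\cap B$. So the masses of the closed currents $[E_b]$ in $B$ tend to 0. By the monotonicity formula, there is $b\in(b_0,c)$ such that $[E_b]=0$ near $x$.

The measure $\sigma$ at level $b$ is supported in $E_b$ and has bounded $2p$-density. So it vanishes near $x$. By Proposition 2, $u$ is $(p-1)$-thin near $x$ at every level in $(b,c)$. This completes the induction.

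For $p=-1$ we get $E_c\cap M_{-1}=\emptyset$, which proves the Theorem. ∎

## VII. Proof of Theorem 2.

**1. Compact manifolds.** Fix a finite atlas. The form $\gamma_0=d^cv+\beta|_{t=t(x)}$ is globally defined. In each chart put $\Omega_1=\Omega+\epsilon\,dv\wedge\gamma_0\ge\omega/2$. Then
$$d(w\gamma_0)=w(\Omega_1-C_3\omega_0).$$
As in (E8), $w^j\Omega_1^j\wedge\omega^{n-j}$ is comparable to $m_j$ formed with the parameter $j\epsilon$.

In case (b), take for $\omega_0$ a multiple of the taming form. The closed form
$$\Omega_2=d(w\gamma_0)+C_3\omega_0=w\Omega_1+(1-w)C_3\omega_0\ge\omega/2$$
has a fixed cohomology class. By Lemma 1, $|\Omega_2^j|\le C\Omega_2^n$. So all powers of $\Omega_2$, and hence of $w\Omega_1$, have bounded mass. Thus $\int_Mm_j\le C$ for every $j$, at every level.

In case (c) we may assume $n\ge2$. The layers $Z_p$ with $p\ge2$ are empty. By Part VI and compactness, $u$ is 1-thin on all of $M$ at all levels close to $c$. At these levels $\int m_{n-1}\le C$, by (E13). Lemma 1 gives
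$$(d(w\gamma_0))^n\ge w^n\big(\tfrac12\Omega_1^n-C\Omega_1^{n-1}\wedge\omega\big).$$
The left hand side has integral 0. So $\int m_n\le C$ as well.

We now use descending induction, starting with $p=n-1$ in case (b) and with $p=1$ in case (c). Suppose that $Y=\bigcup_{k>p}Z_k$ is a finite union of $J$-subvarieties of $M$. Suppose also that $u$ is $p$-thin on $M\setminus Y$ at a single level $b<c$.

Let $b<b'\le c$. By Proposition 2 and the bound for $\int_Mm_q$, the current $[E_{b'}\setminus Y]$ has finite mass. It is closed on $M$, by Proposition 3 and Lemma A3. For $b'=c$ its support is the closure of $Z_p$, as required.

The difference $[E_{b'}\setminus Y]-[E_c\setminus Y]$ also defines a $J$-subvariety of $M$, and its mass tends to 0 as $b'\to c$. By monotonicity it vanishes for some $b'<c$. As in Part VI, $u$ is then $(p-1)$-thin at level $(b'+c)/2$ on $M\setminus(Y\cup Z_p)$. This completes the induction.

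**2. Real dimension 4.** Fix $b<c$, and let $Z$ be the one-dimensional layer of $E_b$. It is enough to show that $E_c\setminus Z$ is locally finite for every such $b$. Indeed, near a given point $Z=Z_1$ when $b$ is close to $c$, by the monotonicity argument just used.

The current
$$T_0=2\pi\nu[Z]=2\pi\Big(b[E_b]+\int_b^\infty[E_t]\,dt\Big)$$
is closed by Proposition 3. It is the restriction of $H$ to $Z$. To check this, note that by (E4) this restriction is absolutely continuous with respect to area. At almost every $x\in Z$ the dilates of $dd^cu$ tend to a closed current with constant density on $\Pi_x$, hence to a multiple $\kappa[\Pi_x]$. A limit of the normalized dilates of $u$ differs from $\frac\kappa{2\pi}\log\operatorname{dist}(\cdot,\Pi_x)$ by a harmonic function. Comparing mean values gives $\kappa=2\pi\nu(x)$.

So $dd^cu-T_0$ has diagonal part between $-C\omega$ and $H$, and has the same off-diagonal part as $dd^cu$. On a small ball the proof of Lemma 3 gives
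$$\tilde\Omega=d(d^c\Psi+\beta)-\operatorname{Av}(y_a^*T_0)+C_3\omega_0\ \ge\ \omega+e^{2t}dt\wedge d\vartheta ,$$
and likewise with $\Phi$ in place of $\Psi$.

Write $\operatorname{Av}(y_a^*T_0)(\cdot,\partial_\vartheta)=d\ell$, where $\ell=0$ on $\{\operatorname{dist}(x,Z)>e^t\}$. Then $\tilde\Omega(\cdot,\partial_\vartheta)=d(\Psi_t-\ell)$. So $\Psi_t-\ell$ increases strictly in $t$, and vanishes on a graph $t=t'(x)$. As in Part II, the restriction of $\tilde\Omega$ to this hypersurface descends to a closed form $\Omega'\ge\omega$.

Let $\nu'$ be the decreasing limit of $\Phi_t-\ell$ as $t\to-\infty$. Off $Z$ we have $\nu'=\nu$. Near a regular point of $Z$ we have $T_0=2\pi\nu_0[Z]$ with $\nu_0$ constant. Dilation to the model $\nu_0\log|z_2|$ shows that $\nu'=\nu-\nu_0$ on $Z$ there. By Theorem 1, the closed set $\{\nu'\ge b\}$ is therefore countable.

Choose a small ball $B$ about the given point whose boundary misses this set. Near $\partial B$, the function $t'$ and the form $\Omega'$ are bounded with their derivatives, uniformly in $L$. By Stokes' formula, $\int_B\Omega'^2\le C$.

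Let $x\in B\cap E_c\setminus Z$. Since $\nu(x)>b$, we have $e^{t(\cdot)}<\operatorname{dist}(\cdot,Z)$ on a fixed neighborhood of $x$, for all large $L$. There $t'=t$ and $\Omega'=\Omega$. Let $\chi$ be a cutoff supported in this neighborhood and equal to 1 near $x$, whose support contains no other point of $E_b$. Then
$$\int\chi\,\epsilon w\,dv\wedge\gamma\wedge\Omega=\int(1-w)(\chi\Omega^2+d\chi\wedge\gamma\wedge\Omega).$$
By Proposition 2 with $p=0$, the limit of the left hand side is at least $1/C$, with $C$ independent of $x$. The term with $d\chi$ tends to 0. So each such $x$ accounts for mass at least $1/C$ in $\int_B\Omega'^2$, and there are finitely many of them. ∎

## Appendix. Three Auxiliary Lemmas.

**Lemma A1.** *Let $x_i,\dots,x_n,y\ge0$. Suppose that for $j>i$ we have $x_j\le y+C\sum\sqrt{x_kx_l}$, the sum being over $k+l=2j-1$, $i\le k,l\le n$. Then $x_j\le C''(x_i+y)$, where $C''$ depends only on $C$ and $n$.*

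**Lemma A2.** *A quasi-plurisubharmonic function $u$ satisfies (E4). Its supremum on $B(x,r)$ differs from the mean value used to define $\Phi(x,\log r)$ by $O(1)$.*

**Lemma A3.** *Let $Y$ be a finite union of $J$-subvarieties of positive dimension. Let $T$ be a current defining a $J$-subvariety of dimension $p\ge1$ of $M\setminus Y$. If $T$ has finite mass, its extension by zero is closed.*

Lemma A3 is a version of the Skoda–El Mir theorem, proved here with Skoda's potential [Sk]. For $Y$ stratified by $J$-complex submanifolds, see [E1], [E2].

**Proof of Lemma A1.** For $K\ge1$ let $X=\max K^{-j}x_j$. Then $X\le x_i+y+C(n+1)K^{-1/2}X$. Take $K$ large. ∎

**Proof of Lemma A2.** We may assume that $u$ is $J$-plurisubharmonic. Then $u\in L^1_{loc}$ and $H\ge0$ [Pa]. The measure $\mu=H\wedge\omega^{n-1}$ is the image of $u$ under a smooth elliptic operator of order 2. So, locally,
$$|du(y)|\le C+C\int|y-z|^{1-2n}d\mu(z).$$
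Hence a bound $\mu(B_\rho)\le C\rho^a$, with $0\le a\le2n-2$, implies $\int_{B_\rho}|du|\le C\rho^{a+1}$.

Let $\chi$ be a cutoff equal to 1 near $x$. By Stokes' formula, $\int\chi\,dd^cu\wedge\Theta^{n-1}=O(1)$. So Lemmas 1 and 2 give
$$r^{2-2n}\mu(B(x,r))\le C+C\int\chi s^{3-2n}|du|\le C(1+r^{a+3-2n}).$$
Thus $a$ can be replaced by $\min(a+1,2n-2)$. Starting from $a=0$, we obtain (E4).

By (E4) and Poincaré's inequality, $u$ has bounded mean oscillation. Through each point $y$ there is a smooth family of $J$-holomorphic discs, one for each unit tangent vector [N-W]. Average the sub-mean value inequality over this family and over radii in $(r/4,r/2)$. For every constant $A$ this gives
$$u(y)-A\le Cr^{-2n}\int_{B(y,r)}|u-A|.$$
The second assertion follows. ∎

**Proof of Lemma A3.** We work locally, with $r=0$ in Part I. Let $\chi_1$ be a cutoff equal to 1 near the ball on which we work. For each of the given subvarieties, of dimension $k$ and with current $[Y_k]$, form the fiber integrals
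$$-\int_y\chi_1|\xi|^{-2k}\omega_\xi^k\wedge[Y_k],\qquad2k\int_y\chi_1|\xi|^{-2k}\,\Gamma^0\wedge\omega_\xi^k\wedge[Y_k].$$
Let $\psi+1$ be the sum of the first ones, and $\alpha$ the sum of the second ones. They are smooth off $Y$, and $\psi\le-1$. By the lower mass bound, $\psi\to-\infty$ at $Y$.

The off-diagonal part of $\omega_\xi$ is $O(|\xi|)$. With Lemma 2(i), this gives $|\alpha-d^c\psi|\le C|\psi|$. By (E3), $|\xi|^{-2k}\Gamma^0\wedge\omega_\xi^k=2^{-k}\Gamma^0\wedge(\Theta^0)^k$. The differential of this form is $2^{-k}\Theta^{k+1}+O(|\xi|^{-2k})$. So $d\alpha\ge-C|\psi|\omega$, by Lemma 1(i).

Let $h(t)=\max(t+4,0)^2$. For large $N$, (E1) gives
$$d\big(h(\psi/N)\alpha\big)\ge\frac{h'(\psi/N)}{2N}\,d\psi\wedge d^c\psi-CN\omega .$$
Integrate against $\chi^2\omega^{p-1}\wedge T$, where $\chi$ is a cutoff. Stokes' formula applies because $h(\psi/N)$ vanishes near $Y$. Since $h\le2h'$ on $(-\infty,0]$, the term linear in $d\psi$ can be absorbed, and we get
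$$\int\chi^2h'(\psi/N)\,|d\psi|_T^2\,d\|T\|\le CN^2.$$

Now let $f$ be smooth, with $f=0$ on $(-\infty,-3]$ and $f=1$ on $[-2,\infty)$. The currents $f(\psi/N)T$ tend to the extension of $T$ by zero. By the Cauchy–Schwarz inequality, their boundaries have local mass at most $C\|T\|(\{\psi\le-2N\})^{1/2}$, which tends to 0. ∎
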